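\documentclass[a4paper, 12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\BA{{\mathbb A}}
\def\BC{{\mathbb C}}
\def\BF{{\mathbb F}}
\def\BK{{\mathbb K}}
\def\BZ{{\mathbb Z}}
\def\CA{{\mathcal A}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\CH{{\mathcal H}}
\def\CO{{\mathcal O}}
\def\CQ{{\mathcal Q}}
\def\CT{{\mathcal T}}
\def\CY{{\mathcal Y}}
\def\Ui{U^{\imath}}
\def\Ei{E^{\imath}}
\def\Di{\DD^{\imath}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rep}{rep}
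\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Localization for quantum symmetric pairs]
{Derived Beilinson-Bernstein equivalence for quantum symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a derived Beilinson-Bernstein equivalence for the coideal subalgebras of quantum symmetric pairs of all finite types, at roots of unity as well as at other values of $q$.
Using the universal $K$-matrix we attach to such a subalgebra a category of twisted $D$-modules on the quantized flag manifold.
We compute the cohomology of the corresponding sheaf of differential operators, and show that the derived global section functor is an equivalence at every regular central character.
For the quantized enveloping algebra itself the result holds over any field and for any $q$.
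In particular, Tanisaki's conjectures are true and his derived equivalence holds unconditionally.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
\subsection{}
Fix a simply-connected simple complex algebraic group $G$ with Borel subgroup $B$, weight lattice $\Lambda$ and Weyl group $W$.
Write $U_\zeta$ for its De Concini-Kac quantized enveloping algebra at a root of unity $\zeta$ of odd order $\ell$.
Following Bezrukavnikov-Mirkovi\'c-Rumynin \cite{BMR}, Tanisaki \cite{T2} studied the derived global section functor
\begin{equation}\label{eq:old}
D^b(\Mod_{coh}(\DD_{\CB_\zeta,t}))\to
D^b(\Mod_f(U_\zeta\otimes_{Z_{Har}(U_\zeta)}\BC_t))
\end{equation}
for twisted $D$-modules on the quantized flag manifold $\CB_\zeta$.
His main theorem says, under some restrictions on $\ell$, that \eqref{eq:old} is an equivalence for regular $t$, provided that a conjectural formula for the cohomology of $\DD_{\CB_\zeta}$ holds.
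He reduced that formula to
\begin{equation}\label{eq:conj}
R\Ind(\CO_\zeta(B)_{\rm ad})\cong\CO_\zeta(G)_{\rm ad}\otimes_{\BC[\Lambda]^W}\BC[\Lambda].
\end{equation}
He later obtained the equivalence for prime powers $\ell$ under further conditions \cite{T3,T4}, and in type $A$ \cite{T5}.
The earlier argument of Backelin-Kremnizer \cite{BK2} has gaps (see \cite[Remark 5.4]{T2}).
For generic $q$ see \cite{T0,BK1}.

\subsection{}
The quantized enveloping algebra $U$ belongs to a larger family.
For each involution of $G$, Letzter \cite{Le} defined a coideal subalgebra $\Ui\subset U$ which quantizes the fixed Lie subalgebra, and the trivial involution gives $\Ui=U$.
Representations of $\Ui$ at roots of unity have recently been studied by Song-Zhang \cite{SZ}.
In general $\Ui$ is not a Hopf subalgebra and comes with no flag manifold of its own.
We know of no localization theorem for this family, even for generic $q$.

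In this paper we remove the conjectural hypothesis from Tanisaki's theorem and extend the theorem to the whole family.
The universal $K$-matrix of $\Ui$ involves a diagram automorphism $\sigma$, and gives a homomorphism from $Z=\BK[\Lambda^\sigma]^{W^\sigma}$ to the center of $\Ui$, where $\BK$ is the base field.
For each character $t$ of $\Lambda^\sigma$ we define a category $\Mod(\Di_t)$ of $\Ui$-equivariant sheaves on the quantized flag manifold of $G$, with a distinguished object $\Di_t$.
Our main result, Theorem \ref{thm:main}, says that
\begin{equation}\label{eq:new1}
R\Gamma(\Di_t)\cong\Ui\otimes_Z\BK_t
\end{equation}
for all $t$, and that
\begin{equation}\label{eq:new2}
R\Gamma:D^b(\Mod(\Di_t))\to D^b(\Mod(\Ui\otimes_Z\BK_t))
\end{equation}
is an equivalence whenever the stabilizer of $t$ in $W^\sigma$ is trivial.
If $t$ is also dominant, then $\Gamma$ is an equivalence of abelian categories.
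The theorem applies
\begin{itemize}
\item[(a)] to $\Ui=U$, over any field and for any invertible $q$;
\item[(b)] to the quantum symmetric pair of every Satake diagram, for any $q\in\BC^\times$ with $q^4\ne1$ (and $q^6\neq1$ in type $G_2$).
\end{itemize}
The proof contains a $\sigma$-twisted form of \eqref{eq:conj}.
Its untwisted case settles the conjectures of \cite{T2} (Corollary \ref{cor:T}).
For singular $t$ we prove only \eqref{eq:new1} and the full faithfulness of localization.
We do not determine for which singular $t$ the functor \eqref{eq:new2} remains an equivalence.

\subsection{}
The proof has three ingredients.

The first is the flatness of a quantum moment map built from the $K$-matrix of Balagovi\'c-Kolb \cite{BaK} and Kolb \cite{Ko2}.
The relation between braided module categories and moment maps is due to Ben-Zvi-Brochier-Jordan \cite{BBJ}.
Twisted reflection equation algebras were used for symmetric pairs by De Commer-Matassa \cite{DM}.

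The second is the twisted form of \eqref{eq:conj}.
We interpret both sides as categorical traces, in the spirit of Ben-Zvi-Nadler \cite{BN}, and let the Demazure functors act on them.
We then conclude by a Morita argument known in equivariant $K$-theory \cite{HLS}.
Related descriptions of $B$-modules in terms of $G$-modules are in Arkhipov-Kanstrup \cite{AK} and Samokhin-van der Kallen \cite{SK}.
For the twisted Grothendieck-Springer resolution at $q=1$ see Xiao-Zhu \cite{XZ}.

The third is a generation theorem, which replaces the Azumaya and Calabi-Yau arguments of \cite{BMR,T2}.
It combines intertwining functors like those of \cite{BMR2} with a filtration by the size of weights, an idea familiar from Bezrukavnikov \cite{Be}.

\subsection{}
Section 1 fixes notation and collects known results.
Section 2 treats twisted Yetter-Drinfeld modules.
In Section 3 we define the category of $D$-modules, prove the flatness and state the main theorem.
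The other two ingredients occupy Section 4 and Section 5, and the proof is completed in Section 6.

\section{Quantized flag manifold}
\subsection{Quantized enveloping algebras}
\subsubsection{}
The symbols $I$, $\alpha_i$, $\varpi_i$, $\rho$, $Q^+$, $\Lambda^+$, $(\,,\,)$ and the generators $e_i$, $f_i$, $k_\lambda$ $(\lambda\in\Lambda)$ have the same meaning as in \cite{T2}.
In particular
\[
\Delta(e_i)=e_i\otimes1+k_i\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes k_i^{-1}+1\otimes f_i.
\]
We write $\Delta(u)=\sum u_{(0)}\otimes u_{(1)}$.

Fix a field $\BK$, a positive integer $d$ with $d(\Lambda,\Lambda)\subset\BZ$, and $q^{1/d}\in\BK^\times$.
Let $U^L$ and $U$ be the Lusztig form and the De Concini-Procesi form (\cite{DP}, \cite[2.3]{T3}), specialized to $\BK$.
There is a Hopf algebra homomorphism $U\to U^L$.
The algebra $U$ is the De Concini-Kac form if
\begin{equation}\label{eq:q}
q^4\ne1,\quad\text{and also $q^6\ne1$ in type $G_2$}.
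\end{equation}

For $J\subset I$ let $P=P_J$ be the corresponding parabolic subgroup containing the negative Borel subgroup $B=P_\emptyset$, and let $L$ be its Levi quotient.
A $P$-module will mean an integrable $\Lambda$-graded module over the subalgebra of $U^L$ generated by $U^{L,\leqq0}$ and the $e_j^{(n)}$ $(j\in J)$.
We write $\Rep P$ for the category of $P$-modules, and $\rep P$ for the finite-dimensional ones.
We regard $L$-modules as $P$-modules, and denote by $\BK_\lambda$ the one-dimensional $B$-module of weight $\lambda$.

The matrix coefficients $c_{y^*,y}(u)=\langle y^*,uy\rangle$ of the objects of $\rep P$ form a Hopf algebra $\CO(P)$.
It is a quotient of $\CO(G)$, and $\Rep P$ is its category of comodules.
We put $(u\cdot f\cdot u')(x)=f(u'xu)$.
As in \cite{BK1} and \cite[Section 4]{T2}, up to an exchange of left and right, a quasi-coherent sheaf on the quantized flag manifold is a left $\CO(G)$-module $M$ in $\Rep B$, and $\Gamma(M)=M^B$.

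\subsubsection{}
We use the universal $R$-matrix
\begin{equation}\label{eq:R}
R=\sum r'\otimes r''=q^{(\,,\,)}\sum_py_p\otimes x_p^L=q^{(\,,\,)}\sum_py^L_p\otimes x_p.
\end{equation}
Here $\{x_p\}$, $\{y_p\}$, $\{x^L_p\}$, $\{y^L_p\}$ are suitably normalized PBW bases of $U^+$, $U^-$, $U^{L,+}$, $U^{L,-}$, with weights $\pm\gamma_p$.
It satisfies $R\Delta=\Delta^{\rm op}R$, $(\Delta\otimes1)R=R_{13}R_{23}$ and $(1\otimes\Delta)R=R_{13}R_{12}$.
For $P$-modules $X,Y$ the action of $R$ followed by the flip is a $P$-isomorphism
\[
c_{X,Y}:X\otimes Y\to Y\otimes X,
\]
provided that $X$ is an $L$-module or $Y$ is a $G$-module.
We denote by $\theta$ the ribbon twist of $\rep G$, normalized by $\theta_{V\otimes V'}=R_{21}R_{12}(\theta_V\otimes\theta_{V'})$.
If $\{v_i\}$ is a basis of $Y\in\rep P$, then $\sum v_i^*\otimes k_{2\rho}v_i\in Y^*\otimes Y$ is invariant.
Quantum traces are formed with this element.

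\subsection{Induction}
Let $\Ind_B^P$ be the right adjoint of the restriction $\Res:\Rep P\to\Rep B$.
Put $\mathsf D_J=\Res\circ R\Ind_B^{P_J}$ and $\mathsf D_i=\mathsf D_{\{i\}}$.
Let $w_J$ be the longest element of the Weyl group of $P_J$.

\begin{proposition}[\cite{APW,RH}]\label{prop:ind}
Let $P=P_J$.
\begin{itemize}
\item[\rm(i)] $R^i\Ind_B^P$ commutes with direct limits, and with tensoring by $P$-modules on either side.
\item[\rm(ii)] For a reduced expression $w_J=s_{i_1}\cdots s_{i_m}$ the natural morphism $\mathsf D_J\to\mathsf D_{i_1}\cdots\mathsf D_{i_m}$ is an isomorphism.
The functor $R^i\Ind_B^P$ preserves finite-dimensionality and vanishes for $i>m$.
\item[\rm(iii)] If $(\lambda,\alpha_j^\vee)\geqq0$ for all $j\in J$, then $R\Ind_B^P\BK_\lambda$ is the dual Weyl module of $L$ with highest weight $\lambda$.
If $(\lambda,\alpha_j^\vee)=-1$ for some $j\in J$, it is zero.
\end{itemize}
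\end{proposition}

We recall why (ii) needs no condition on $\BK$ or $q$.
An indecomposable injective $B$-module is a direct limit of modules $\BK_\lambda\otimes V$ with $\lambda\in\Lambda^+$ and $V\in\rep G$.
So it is enough to see that $\mathsf D_{i_1}\cdots\mathsf D_{i_m}\BK_\lambda=\Ind_B^P\BK_\lambda$.
Let $H_w$ be the dual Demazure modules, with $H_1=\BK_\lambda$ and $H_{w_J}=\Ind_B^P\BK_\lambda$.
If $s_iw>w$, then $H_{s_iw}$ is a $P_{\{i\}}$-module.
Kashiwara's string property \cite{Ka} holds over $\BZ[q^{\pm1}]$ (\cite[Sections 3, 5]{RH}).
It shows that the kernel of $H_{s_iw}\to H_w$ is filtered, over the rank one Borel subalgebra, by kernels of evaluation maps $\Ind\BK_n\to\BK_n$ with $n\geqq0$.
These are killed by derived induction, whence $\mathsf D_iH_w=H_{s_iw}$.

\subsection{Diagram automorphisms}
Fix an automorphism $\sigma$ of the Dynkin diagram.
It acts on $U$ and $U^L$ and fixes $R$.
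From now on all parabolic subgroups are $\sigma$-stable.
For a $P$-module $Y$, let $Y^\sigma$ be the same space with $u$ acting as $\sigma(u)$.

For a $\sigma$-orbit $J\subset I$ put
\[
\omega_J=\sum_{j\in J}\varpi_j,\qquad s_J=w_J,\qquad\beta_J=\omega_J-s_J\omega_J.
\]
Either $J$ consists of pairwise non-adjacent nodes, or it is of type $A_2$.
The fixed subgroup $W^\sigma$ is a Coxeter group with generators $s_J$, and lengths in $W$ add along its reduced expressions \cite[\S1]{St1}.
The $\omega_J$ form a basis of $\Lambda^\sigma$, and $s_J$ fixes $\omega_{J'}$ for $J'\ne J$.
Hence the $\beta_J$ are the simple roots of a reduced root system $\Delta_\sigma$ with Weyl group $W^\sigma$ and weight lattice $\Lambda^\sigma$.

For $\nu\in\Lambda$ let $\bar\nu$ be the average of its $\sigma$-orbit.
Since $\sigma$ permutes a basis of $\Lambda$, we have $\bar\nu=0$ if and only if $\nu\in(1-\sigma)\Lambda$.

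\subsection{Quantum symmetric pairs}
\subsubsection{}
By a \emph{matrix} over an algebra $A$ we mean a family $X_V\in\End(V)\otimes A$ which is natural in $V\in\rep G$.
Taking entries identifies it with a linear map $\CO(G)\ni f\mapsto X(f)\in A$.
We put $X^\sigma_V=X_{V^\sigma}$.
In $\End(V\otimes V')\otimes A$ we write $X_1=X_V$, $X_2=X_{V'}$ and $X_{(12)}=X_{V\otimes V'}$.
The actions of $R$, $R_{21}$, $(\sigma\otimes1)R$ on $V\otimes V'$ are written $R_{12}$, $R_{21}$, $R^\sigma_{12}$.

The elements $R^{\pm1}$ remain invertible when the multiplication of one tensor factor is reversed.
Hence the entries of $X_1R_{12}^{\pm1}X'_2$ are obtained from those of $X_1X'_2$ by a linear automorphism of $\CO(G)\otimes\CO(G)$, and likewise for $X'_2R_{12}^{\pm1}X_1$.
We refer to this as \emph{removing the middle factor}.

Letting the first (resp.\ second) leg of $R$ act on $V$, we obtain from \eqref{eq:R} a matrix $L^+$ (resp.\ $L^-$) over $U$.
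We have
\begin{equation}\label{eq:L}
L^+_{(12)}=L^+_1L^+_2,\quad L^-_{(12)}=L^-_2L^-_1,\quad
L^+_1R_{12}L^-_2=L^-_2R_{12}L^+_1.
\end{equation}

Let $\Ui\subset U$ be a subalgebra with $\Delta(\Ui)\subset\Ui\otimes U$.
We call it \emph{admissible} if it is equipped with $\sigma$ and an invertible matrix $\chi$ over $\BK$ such that:
\begin{itemize}
\item[(K0)] $\{\lambda\in\Lambda\mid k_\lambda\in\Ui\}$ is a group;
\item[(K1)] $\chi_V:V\to V^\sigma$ is $\Ui$-linear;
\item[(K2)] the entries of $L^{+\sigma}\chi L^-$ lie in $\Ui$;
\item[(K3)] $\chi_{(12)}=R_{21}\chi_2R^\sigma_{12}\chi_1$.
\end{itemize}
The last three conditions are Kolb's axioms \cite{Ko2}.
The algebra $U$ is admissible, with $\sigma=1$ and $\chi=\theta$.

Masuoka \cite[Theorem 1.3]{Ma} showed that a pointed Hopf algebra is faithfully flat, on both sides, over a right coideal subalgebra whose group-like elements form a group.
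So (K0) implies that $U$ is faithfully flat over $\Ui$.

\subsubsection{}
Let $(I_\bullet,\tau)$ be a Satake diagram.
Put $\Theta=-w_{I_\bullet}\tau$ and $\sigma=-w_I\tau$, and take $d$ sufficiently divisible.
Over $\BF=\BC(q^{1/d})$, with $q$ an indeterminate, Letzter's algebra $\Ui_\BF$ is generated by the $e_j$ $(j\in I_\bullet)$, the $k_\lambda$ $(\lambda\in\Lambda^\Theta)$, and
\[
B_i=f_i\quad(i\in I_\bullet),\qquad
B_i=f_i+\varsigma_iT_{w_{I_\bullet}}(e_{\tau i})k_i^{-1}\quad(i\notin I_\bullet).
\]
We take the standard parameters $\varsigma_i\in\pm q^\BZ$ of Bao-Wang \cite{BW}, chosen $\sigma$-invariant.
Let $\BA\subset\BF$ be the local ring at a complex value of $q^{1/d}$ satisfying \eqref{eq:q}.
Put $\Ui_\BA=\Ui_\BF\cap U_\BA$ and $\Ui=\BC\otimes_\BA\Ui_\BA$.

\begin{proposition}\label{prop:qsp}
This algebra $\Ui$ is an admissible subalgebra of $U$.
\end{proposition}
\begin{proof}
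Choose monomials in the $f_i$ which form an $\BA$-basis of $U^-_\BA$.
By induction on their length, the same monomials in the $B_i$ form a basis of $U_\BA$ as a left $U^{\geqq0}_\BA$-module.
By \cite[Proposition 6.2]{Ko1} they also form a basis of $\Ui_\BF$ over the subalgebra generated by the $e_j$ $(j\in I_\bullet)$ and the $k_\lambda$ $(\lambda\in\Lambda^\Theta)$.
Hence $\Ui_\BA$ is a direct summand of $U_\BA$, and $\Ui$ is a right coideal subalgebra of $U$ which contains $k_\lambda$ exactly for $\lambda\in\Lambda^\Theta$.
This gives (K0).

Over $\BF$, conditions (K1)--(K3) for the universal $K$-matrix are the main results of \cite{BaK} and \cite[Theorem 3.11]{Ko2}.
(When the $R$-matrix is replaced by $R_{21}^{-1}$, the $K$-matrix is replaced by its inverse.)
The $K$-matrix is a product of the quasi $K$-matrix, braid group operators, and a function on weights whose values are monomials in $q^{\pm1/d}$.
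The quasi $K$-matrix has constant term $1$, and its components lie in the Lusztig form by \cite[Theorem 5.3]{BW}.
Hence $\chi^{\pm1}$ are defined over $\BA$, and (K1)--(K3) specialize.
\end{proof}

\section{Representations}
\subsection{Twisted Yetter-Drinfeld modules}
Let $\CY(P)$ be the category of $P$-modules $M$ with a right $\CO(P)$-module structure such that
\[
b_Y:M\otimes Y\to Y^\sigma\otimes M,\qquad m\otimes y\mapsto\sum_iv_i\otimes m\,c_{v_i^*,y}
\]
is $P$-linear for every $Y\in\rep P$.
Here $\{v_i\}$ is a basis of $Y$.
Associativity of the action means $b_{Y\otimes Y'}=(1\otimes b_{Y'})(b_Y\otimes1)$.
The forgetful functor $\CY(P)\to\Rep P$ has the left adjoint
\[
M_P(X)=X\otimes\CO(P),
\]
where $P$ acts in such a way that the maps
\begin{equation}\label{eq:coend}
(Y^\sigma)^*\otimes X\otimes Y\to M_P(X),\qquad y^*\otimes x\otimes y\mapsto x\otimes c_{y^*,y}
\end{equation}
are $P$-linear.
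By Proposition \ref{prop:ind} (i), $\Ind_B^P$ defines a functor $\CY(B)\to\CY(P)$, and the counit $\Ind_B^PM\to M$ is $\CO(P)$-linear.

\subsection{Central characters}
For $\lambda\in\Lambda$ let $e(\lambda)\in\CO(B)$ be $q^{(2\rho,\lambda)}$ times the matrix coefficient of $\BK_\lambda$.
Let $Z_P\subset\CO(P)$ be the subalgebra spanned by the functions
\[
f(u)=\tr(k_{2\rho}\varphi u;Y)\qquad(Y\in\rep L,\ \varphi\in\Hom_L(Y^\sigma,Y)).
\]
Thus $Z_B=\bigoplus_{\lambda\in\Lambda^\sigma}\BK e(\lambda)$, and we let $W^\sigma$ act on it by permuting the $e(\lambda)$.
Put $Z=Z_G$.
For $f\in Z_P$ and $M\in\CY(P)$ define
\[
z_f(m)=\sum(r''m)(r'\cdot f)\qquad(m\in M).
\]
Only the part of $R$ belonging to $L$ contributes.
For $P=B$ this reads
\begin{equation}\label{eq:z}
z_{e(\lambda)}(m)=q^{(\lambda,\nu)}m\,e(\lambda)\qquad(m\in M_\nu,\ \lambda\in\Lambda^\sigma).
\end{equation}

\begin{lemma}\label{lem:center}
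\begin{itemize}
\item[\rm(i)] Restriction to $B$ identifies $Z_P$ with the invariants in $Z_B$ of the $\sigma$-fixed part of the Weyl group of $P$.
\item[\rm(ii)] $f\mapsto z_f$ is an action of $Z_P$ by natural endomorphisms of the objects of $\CY(P)$.
\item[\rm(iii)] A $B$-linear and $\CO(P)$-linear map from an object of $\CY(P)$ to an object of $\CY(B)$ is $Z_P$-linear.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The map $\varphi$ preserves the socle filtration of $Y$.
So $Z_P$ is spanned by the functions attached to simple modules with highest weight $\lambda\in\Lambda^\sigma$, where $\varphi$ fixes the highest weight vector.
Such a function restricts to $\sum_{\xi\in\Lambda^\sigma}\tr(\varphi;Y_\xi)e(\xi)$.
This is invariant, because $\varphi$ commutes with Lusztig's operator $T_{s_J}$ for each orbit $J$ belonging to $L$.
Its leading term is $e(\lambda)$, so these restrictions form a basis of the invariants.

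(ii) The map $z_f$ is the partial quantum trace over $Y$ of the $P$-endomorphism $g=(\varphi\otimes1)b_Yc_{Y,M}$ of $Y\otimes M$.
Hence it is $P$-linear.
Let $Y'\in\rep P$ and $c=c_{Y,Y'^\sigma}$.
The naturality of $b$ with respect to $c_{Y,Y'}$, and that of $c_{Y,\bullet}$ with respect to $b_{Y'}$, give
\[
(1\otimes b_{Y'})(g\otimes1)=(c^{-1}\otimes1)(1\otimes g)(c\otimes1)(1\otimes b_{Y'}).
\]
When we take the trace over $Y$, the factors $c^{\pm1}$ cancel by naturality.
We obtain $b_{Y'}(z_f\otimes1)=(1\otimes z_f)b_{Y'}$.
If $f'$ comes from $(Y',\varphi')$, then $ff'$ comes from $Y\otimes Y'$, and taking the trace over $Y$ first gives $z_{ff'}=z_fz_{f'}$.

(iii) The restriction of $r'\cdot f$ to $B$ is $r'\cdot(f|_B)$, and $y^L_p\cdot e(\lambda)=0$ for $\gamma_p\ne0$.
So only the Cartan part of $R$ survives, and we get \eqref{eq:z}.
\end{proof}

Let $F$ be a commutative $Z_B$-algebra.
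We denote by $\CY_F(P)$ the category of objects of $\CY(P)$ with an action of $F$ by endomorphisms, extending the action of $Z_P$.
It is a Grothendieck category.
The left adjoint of its forgetful functor to $\Rep P$ is
\[
M_{P,F}(X)=M_P(X)\otimes_{Z_P}F.
\]
We abbreviate $M_F=M_{B,F}$.
Since $\CO(B)$ is free over $\bigoplus_{\lambda\in\Lambda}\BK e(\lambda)$, the module $M_B(X)$ is free over $Z_B$, and $M_F$ is exact.
By Lemma \ref{lem:center} (iii), $\Ind_B^P$ maps $\CY_F(B)$ to $\CY_F(P)$.

We call $F$ \emph{regular} if $1-e(\beta)$ is invertible in $F$ for all $\beta\in\Delta_\sigma$.
A character $t:\Lambda^\sigma\to\BK^\times$ defines an algebra $\BK_t$.
As $\Lambda^\sigma$ is the weight lattice of $\Delta_\sigma$, this algebra is regular if and only if $t$ has trivial stabilizer in $W^\sigma$ (see \cite{St1}).

\subsection{Reflection equation algebra}
Define $\tilde\CY(P)$ in the same way as $\CY(P)$, but with a right action of $\CO(G)$ and with $Y$ ranging over $\rep G$.
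Every object of $\rep P$ is a subquotient of a $G$-module.
So $\CY(P)$ is the full subcategory of $\tilde\CY(P)$ where the action factors through $\CO(P)$.

For $M\in\tilde\CY(P)$ put $K_V=b_Vc_{M,V}^{-1}:V\otimes M\to V^\sigma\otimes M$.
Label $M$ by $0$.
The multiplicativity of $b$ reads $K_{(12)}R_{02}=K_2R_{02}K_1$, and the $P$-linearity of $K_1$ gives $K_1R_{12}R_{02}=R^\sigma_{12}R_{02}K_1$.
So the multiplicativity is equivalent to
\begin{equation}\label{eq:RE}
K_{(12)}=K_2(R^\sigma_{12})^{-1}K_1R_{12}.
\end{equation}
Let $\CA$ be the universal algebra with a matrix $K$ satisfying \eqref{eq:RE} and $K(1)=1$.
Removing the middle factor, we see that $K:\CO(G)\to\CA$ is surjective.
In $M_G(\BK)=\CO(G)$ we have $K(f)1=f$.
Hence
\begin{equation}\label{eq:A}
\CA\cong M_G(\BK)\qquad(a\leftrightarrow a1).
\end{equation}
This makes $\CA$ an algebra in $\Rep G$, and $\tilde\CY(P)$ is the category of left $\CA$-modules in $\Rep P$.
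Under \eqref{eq:A} the algebra $Z$ becomes a subalgebra of $\CA^G$, and $z_f$ is right multiplication by $f$.

For $V'\in\Rep G$ and $M\in\tilde\CY(B)$ we make $V'\otimes M$ an object of $\tilde\CY(B)$ by means of $(c_{Y^\sigma,V'}^{-1}\otimes1)(1\otimes b_Y)$.
Its matrix $K$ is
\begin{equation}\label{eq:VM}
(R^\sigma_{12})^{-1}K_1R_{21}^{-1}.
\end{equation}
If $M\in\CY(B)$, the definition makes sense for all $Y\in\rep B$, so that $V'\otimes M\in\CY(B)$.
By \eqref{eq:z}, $Z_B$ then acts on $V'\otimes M$ through the factor $M$.

\section{The category of $D$-modules}
In this section $\Ui$ is an admissible subalgebra.

\subsection{Ring of differential operators}
\subsubsection{}
Let $E=U\otimes\CO(G)$ be the algebra with subalgebras $U$, $\CO(G)$ and relations $fu=\sum u_{(0)}(f\cdot u_{(1)})$.
It contains the subalgebra
\[
\Ei=\Ui\otimes\CO(G)\cong\CO(G)\otimes\Ui.
\]
Both are algebras in $\Rep G$, where $G$ acts trivially on $U$ and by $f\mapsto u\cdot f$ on $\CO(G)$.
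Let $T$ be the matrix with $T(f)=f$, and let $\pi(u)$ denote the action of $u\in U$ on $V$.
The defining relation is $Tu=\sum\pi(u_{(1)})u_{(0)}T$.
Hence
\begin{equation}\label{eq:T}
\begin{gathered}
T_{(12)}=T_1T_2,\qquad R_{12}T_1T_2=T_2T_1R_{12},\\
T_2L^+_1=R_{12}L^+_1T_2,\qquad T_2L^-_1=L^-_1R_{21}T_2.
\end{gathered}
\end{equation}
Put $T^+=T^{-1}L^+$ and $T^-=L^-T$.

\begin{lemma}\label{lem:rel}
We have
\begin{itemize}
\item[\rm(a)] $uT^+=\sum T^+\pi(u_{(0)})u_{(1)}$ and $T^-u=\sum\pi(u_{(0)})u_{(1)}T^-$ for $u\in U$;
\item[\rm(b)] $T^+_1T_2=T_2R_{12}^{-1}T^+_1$ and $T^-_1T_2=T_2T^-_1R_{21}^{-1}$;
\item[\rm(c)] $T^+_1R_{12}T^-_2=T^-_2R_{12}^{-1}T^+_1$;
\item[\rm(d)] $T^\pm_{(12)}=T^\pm_2T^\pm_1R_{21}^{-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from $R\Delta=\Delta^{\rm op}R$.
By \eqref{eq:L} and \eqref{eq:T},
\begin{align*}
T^+_1T_2&=T_1^{-1}R_{12}^{-1}T_2L^+_1=T_2R_{12}^{-1}T^+_1,\\
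T_2T^-_1&=L^-_1R_{21}T_2T_1=T^-_1T_2R_{21},\\
T^+_1R_{12}T^-_2&=T_1^{-1}L^-_2R_{12}L^+_1T_2=L^-_2T^+_1T_2=T^-_2R_{12}^{-1}T^+_1,\\
T^+_2T^+_1&=T_2^{-1}T_1^{-1}R_{21}L^+_2L^+_1=T_2^{-1}T_1^{-1}L^+_1L^+_2R_{21},\\
T^-_2T^-_1&=L^-_2L^-_1T_1T_2R_{21}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:mu}
There is a homomorphism $\mu:\CA\to\Ei$ of algebras in $\Rep G$ which sends $K$ to the matrix
\[
K^\imath=T^{+\sigma}\chi\theta\,T^-.
\]
Its image commutes with $\Ui$, and
\begin{equation}\label{eq:moment}
K^\imath_1T_2=T_2(R^\sigma_{12})^{-1}K^\imath_1R_{21}^{-1}.
\end{equation}
In particular, $\mu(Z)$ lies in the center of $\Ui=(\Ei)^G$.
\end{lemma}
\begin{proof}
By naturality $\theta$ commutes with every matrix.
So we have $K^\imath=\theta(T^\sigma)^{-1}(L^{+\sigma}\chi L^-)T$.
By (K2) its entries lie in $\Ei$, and they transform under $G$ as in \eqref{eq:coend}.
By (d), (K3) and (c),
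\begin{align*}
K^\imath_{(12)}
&=T^{+\sigma}_2T^{+\sigma}_1\chi_2R^\sigma_{12}\chi_1T^-_2T^-_1R_{12}\theta_1\theta_2\\
&=T^{+\sigma}_2\chi_2T^-_2(R^\sigma_{12})^{-1}T^{+\sigma}_1\chi_1T^-_1R_{12}\theta_1\theta_2,
\end{align*}
which is \eqref{eq:RE}.
The commutation with $u\in\Ui$ follows from (a) and (K1), because $u_{(0)}\in\Ui$.
Formula \eqref{eq:moment} follows from (b).
\end{proof}

\subsubsection{}
The next result allows us to pass from $\CA$ to $\Ui$.

\begin{proposition}\label{prop:flat}
$\Ei$ is flat as a right $\CA$-module via $\mu$.
\end{proposition}
\begin{proof}
We have $E=U\otimes_{\Ui}\Ei$, and $U$ is faithfully flat over $\Ui$.
So it suffices to show that $E$ is flat.

Let $C^\pm\subset E$ be the span of the entries of $T^\pm$.
By Lemma \ref{lem:rel} (d) it is a subalgebra.
Applying (d) to the invariant vector of $V\otimes V^*$, we see that the inverse of $T^+_{V^*}$ has entries in $C^+$.
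So $T^+$ is invertible over $C^+$.
Since $L^+$ is invertible and the antipode is bijective, $f\otimes u\mapsto T^+(f)u$ is a bijection $\CO(G)\otimes U\to E$.
By (a) the same holds for
\begin{equation}\label{eq:UC}
U\otimes\CO(G)\to E,\qquad u\otimes f\mapsto uT^+(f).
\end{equation}

Consider the matrix $N=T^-T^+=L^-L^+$ over $U$, and let $U_f$ be the span of its entries.
If $1_\xi$ is the projection onto the weight $\xi$, then
\begin{equation}\label{eq:N}
N(f)=\sum_{p,p',\xi}f(x^L_{p}1_\xi y^L_{p'})\,k_{\xi+\gamma_{p}}y_{p}k_\xi x_{p'}.
\end{equation}
By the triangular decompositions, $N$ is injective and $U_f$ is contained in $U_\diamondsuit=\bigoplus_{\gamma,\xi}U^-_{-\gamma}k_{\gamma+2\xi}U^+$.
Since $T^-=N(T^+)^{-1}$, it follows from \eqref{eq:UC} that $f\otimes g\mapsto T^-(f)T^+(g)$ is a bijection of $\CO(G)\otimes\CO(G)$ onto
\[
E_f:=C^-C^+=U_fC^+.
\]
Removing the middle factors in (c), we find that $f\otimes g\mapsto T^+(f)T^-(g)$ is also a bijection onto $E_f$.
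In particular $E_f$ and $U_f=E_f\cap U$ are subalgebras.
Now $K^\imath$ is obtained from $T^-$ by left multiplication with a matrix which is invertible over $C^+$.
Hence
\[
C^+\otimes\CA\to E_f,\qquad h\otimes a\mapsto h\mu(a)
\]
is bijective, and $E_f$ is a free right $\CA$-module.

It remains to compare $U_f$ with $U$, as in \cite[Section 3]{T2}.
Let $V$ be the Weyl module generated by a lowest weight vector $v$ of weight $-\lambda$, where $\lambda\in\Lambda^+$.
Applying \eqref{eq:N} to the coefficients $c_{v^*,v}$ gives $k_{-2\lambda}\in U_f$.
For fixed $\gamma$ and large $\lambda$ we have $U^{L,+}_\gamma\cong V_{-\lambda+\gamma}$, and the same coefficients give $U^-_{-\gamma}k_{\gamma-2\lambda}\subset U_f$.
The dual Weyl modules give in the same way $k_{-2\lambda}U^+_\gamma\subset U_f$.
Thus $U_\diamondsuit$ is the directed union of the $k_{2\lambda}U_f$ $(\lambda\in\Lambda^+)$.
By \eqref{eq:UC},
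\[
E=\bigoplus_{\xi}\ \bigcup_{\lambda\in\Lambda^+}k_{\xi+2\lambda}E_f,
\]
where $\xi$ runs through representatives of $\Lambda/2\Lambda$.
Each $k_{\xi+2\lambda}E_f$ is a free right $\CA$-module, so $E$ is flat.
\end{proof}

\subsection{Category of $D$-modules}
A left $\Ei$-module in $\Rep B$ is a $\Ui$-equivariant quasi-coherent sheaf on the quantized flag manifold.
Through $\mu$ it is an object of $\tilde\CY(B)$.
We call it a \emph{$\Di$-module} if it belongs to $\CY(B)$.
Explicitly, the condition is
\begin{equation}\label{eq:D}
K^\imath_Vc_{M,V}(M\otimes Y)\subset Y^\sigma\otimes M
\end{equation}
for every $V\in\rep G$ and every $B$-submodule $Y\subset V$.

\begin{remark}
{\rm
For $\Ui=U$, condition \eqref{eq:D} for the $B$-stable lines $Y$ is the counterpart of the relations $\Omega'(\varphi)$ in \cite[2.5]{T2}.
We will not need to compare the two categories, because the results of \cite{T2} will be deduced from Theorem \ref{thm:ind}.
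}
\end{remark}

\begin{lemma}\label{lem:action}
For an $\Ei$-module $M$ in $\Rep B$, the action $\Ei\otimes M\to M$ is a morphism in $\tilde\CY(B)$, where the factor $\Ei$ is regarded merely as a $G$-module.
\end{lemma}
\begin{proof}
For the subalgebra $\CO(G)$ compare \eqref{eq:moment} with \eqref{eq:VM}.
The subalgebra $\Ui$ is a trivial $G$-module commuting with $\mu(\CA)$.
The action of $\Ei$ is the composite of these two actions.
\end{proof}

It follows that the action of $Z_B$ on a $\Di$-module commutes with $\Ei$.
For a commutative $Z_B$-algebra $F$ let $\Mod(\Di_F)$ be the category of $\Di$-modules with an action of $F$ by endomorphisms, extending that of $Z_B$.
It is a Grothendieck category.
Let $\Mod_{coh}(\Di_F)$ consist of the objects which are finitely generated over $\Ei\otimes F$.

Let $M\in\CY_F(B)$.
The map $M\to\Ei\otimes_\CA M$ is $\CA$-linear.
Hence, by Lemma \ref{lem:action}, the surjection $\Ei\otimes M\to\Ei\otimes_\CA M$ is a morphism in $\tilde\CY(B)$.
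Its source lies in $\CY_F(B)$, and therefore so does its target.
We obtain a functor
\begin{equation}\label{eq:free}
\Ei\otimes_\CA(\bullet):\CY_F(B)\to\Mod(\Di_F).
\end{equation}
It is left adjoint to the forgetful functor, and it is exact by Proposition \ref{prop:flat}.
Put
\[
\Di_F(X)=\Ei\otimes_\CA M_F(X),\qquad\Di_F=\Di_F(\BK),\qquad\Ui_F=\Ui\otimes_ZF.
\]
Then $\Hom(\Di_F,M)=\Gamma(M)$.
For $m\in\Gamma(M)$ and $f\in Z$, both $\mu(f)m$ and $z_f(m)$ are equal to $mf$.
So $\Gamma(M)$ is a $\Ui_F$-module.
For $F=\BK_t$ we use the subscript $t$.

\subsection{Derived Beilinson-Bernstein equivalence}
For $\gamma\in\Lambda$ let $q^{2\gamma}$ be the character $\lambda\mapsto q^{2(\gamma,\lambda)}$ of $\Lambda^\sigma$.
We call $t$ \emph{dominant} if $tq^{2\gamma}\notin W^\sigma t$ for all nonzero $\gamma\in Q^+$.
For example, if $q$ is not a root of unity, then $q^{2(\lambda+\rho)}$ is regular and dominant for every $\lambda\in\Lambda^+$.

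\begin{theorem}\label{thm:main}
Let $\BK$ and $q$ be arbitrary, let $\Ui\subset U$ be admissible, and let $F$ be a commutative $Z_B$-algebra.
\begin{itemize}
\item[\rm(i)] We have $\Gamma(\Di_F)\cong\Ui_F$ and $R^i\Gamma(\Di_F)=0$ for $i\ne0$.
The functor
\[
R\Gamma:D(\Mod(\Di_F))\to D(\Mod(\Ui_F))
\]
has a fully faithful left adjoint.
\item[\rm(ii)] If $F$ is regular, then $R\Gamma$ is an equivalence, and it restricts to an equivalence of the bounded derived categories.
\item[\rm(iii)] If $F$ is regular and $\Ei\otimes F$ is left noetherian, then $R\Gamma$ gives
\[
D^b(\Mod_{coh}(\Di_F))\cong D^b(\Mod_f(\Ui_F)),
\]
where $\Mod_f$ denotes finitely generated modules.
The noetherian hypothesis holds if $F$ is noetherian, $\BK=\BC$ and $q=\zeta$ is as in \cite{T2}.
\item[\rm(iv)] If $t$ is regular and dominant, then $\Gamma:\Mod(\Di_t)\to\Mod(\Ui_t)$ is an equivalence.
\end{itemize}
\end{theorem}
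The proof will be given in Section \ref{sec:proof}.

\section{Induction functor}
\subsection{}
The aim of this section is the following twisted form of \eqref{eq:conj}.

\begin{theorem}\label{thm:ind}
Let $P_0$ be $G$, or $P_J$ for a $\sigma$-orbit $J$.
For $X\in\rep P_0$ the restriction map $M_{P_0}(X)\to M_B(X)$ induces an isomorphism
\[
M_{P_0}(X)\otimes_{Z_{P_0}}Z_B\cong R\Ind_B^{P_0}M_B(X).
\]
\end{theorem}

\begin{corollary}\label{cor:ind}
For any commutative $Z_B$-algebra $F$ we have
$R\Ind_B^{P_0}M_F(X)\cong M_{P_0,F}(X)$.
In particular, the functor $M_{P_0,F}$ is exact.
\end{corollary}
\begin{proof}
The $Z_B$-module $F$ has a finite projective resolution, and $M_B(X)$ is free over $Z_B$.
Hence
\[
R\Ind_B^{P_0}M_F(X)\cong(M_{P_0}(X)\otimes_{Z_{P_0}}Z_B)\otimes^L_{Z_B}F.
\]
The left side lies in degrees $\geqq0$ and the right side in degrees $\leqq0$.
\end{proof}

\subsection{Traces}
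For a small dg category $\CC$ with an endofunctor $\Phi$, let $\Tr(\CC,\Phi)$ be the Hochschild complex, whose terms are sums of
\begin{equation}\label{eq:HH}
\Hom(Y_0,Y_1)\otimes\cdots\otimes\Hom(Y_{n-1},Y_n)\otimes\Hom(Y_n,\Phi Y_0).
\end{equation}
It is the trace of $\Phi$ on the derived category of $\CC$-modules.
We use two standard properties (see \cite{BN,HSS}), in which functors may be quasi-functors.
First, $\CC$ may be replaced by a full subcategory which generates it as a thick subcategory.
Second, a functor $\Psi:\CC\to\CC'$ together with an isomorphism $\Psi\Phi\cong\Phi'\Psi$ induces a map on the cohomology of the traces.
This map depends only on the isomorphism class of the pair, and is compatible with composition.

Fix $X,V\in\rep P_0$.
For $P\subset P_0$ let $\CC_P$ be the dg derived category $D^b(\rep P)$.
Define $\Phi$ by
\[
R\Hom_P(Y,\Phi Y')=R\Hom_P(Y^\sigma\otimes V,X\otimes Y').
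\]
Thus $\Phi$ tensors on the left by $X$ and on the right by a dual of $V$, and twists by $\sigma^{-1}$.
The functor $\Res$ commutes with $\Phi$.
By Proposition \ref{prop:ind} (i) so does $R\Ind_B^P$, compatibly with the adjunction.
For $\lambda\in\Lambda^\sigma$ the endofunctor $\BK_\lambda\otimes(\bullet)$ of $\CC_B$ commutes with $\Phi$ by means of $c_{\BK_\lambda,X}$.

\begin{lemma}\label{lem:trace}
We have $\Tr(\CC_P,\Phi)\cong R\Hom_P(V,M_P(X))$.
Under this isomorphism $\Res$ induces the map given by $M_P(X)\to M_B(X)$, and $\BK_\lambda\otimes(\bullet)$ induces $z_{e(\lambda)}$.
\end{lemma}
\begin{proof}
The simple $P$-modules are absolutely simple.
By the K\"unneth formula, $(Y,Y')\mapsto Y^*\boxtimes Y'$ is therefore a Morita equivalence $\CC_P^{\rm op}\otimes\CC_P\to D^b(\rep(P\times P))$.
Regard $\CO(P)$ as the $(P\times P)$-module for which the coefficient maps $Y^*\boxtimes Y\to\CO(P)$ are homomorphisms.
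It is injective for the second factor, and
\begin{equation}\label{eq:diag}
R\Hom_{P\times P}(Y^*\boxtimes Y',\CO(P))\cong R\Hom_P(Y',Y).
\end{equation}

For a $(P\times P)$-module $N$, let $\Xi(N)$ be $X\otimes N$, with $u$ acting by $u_{(1)}$ on $X$ and by $\sigma(u_{(0)})\otimes u_{(2)}$ on $N$.
This is an exact functor to $\Rep P$.
We have $\Xi(Y^*\boxtimes Y')=(Y^\sigma)^*\otimes X\otimes Y'$ and $\Xi(\CO(P))=M_P(X)$.
The functor $R\Hom_P(V,\Xi(\bullet))$ takes the value $R\Hom_P(Y,\Phi Y')$ on $Y^*\boxtimes Y'$.
Hence the Yoneda lemma gives, for finite-dimensional $N$,
\[
R\Hom_P(V,\Xi(N))\cong\int^{Y,Y'}R\Hom_P(Y,\Phi Y')\otimes R\Hom_{P\times P}(Y^*\boxtimes Y',N),
\]
where the integral denotes the derived tensor product over $\CC_P^{\rm op}\otimes\CC_P$.
Both sides commute with direct limits of modules, so we may take $N=\CO(P)$.
By \eqref{eq:diag} the right side is then $\Tr(\CC_P,\Phi)$.

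Under \eqref{eq:diag}, the effect of $\Res$ on morphisms corresponds to $\CO(P)\to\CO(B)$.
The effect of $\BK_\lambda\otimes(\bullet)$ corresponds to the map which sends a coefficient of $Y$ to the same coefficient of $\BK_\lambda\otimes Y$.
Indeed, in each case we have a morphism between two modules, which is determined by its effect on $\Hom$ in degree $0$.
In the second case $c_{\BK_\lambda,X}$ contributes $q^{(\lambda,\nu)}$ on $X_\nu$, and the invariant of $\BK_\lambda^*\otimes\BK_\lambda$ contributes $q^{(2\rho,\lambda)}$.
The resulting map is $x\otimes f\mapsto q^{(\lambda,\nu)}x\otimes e(\lambda)f$, which is $z_{e(\lambda)}$.
\end{proof}

Put $H_P=\bigoplus_i\Ext^i_P(V,M_P(X))$.
The map $\res:H_P\to H_B$ induced by $\Res$ is $Z_P$-linear by Lemma \ref{lem:center}.
It is injective, because $R\Ind_B^P\circ\Res$ is isomorphic to the identity.
The functor $\mathsf D_J$ induces an idempotent $D_J$ on $H_B$ with image $\res H_{P_J}$.

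\subsection{Rank one}
\begin{lemma}\label{lem:rank1}
Let $J$ be a $\sigma$-orbit with $P=P_J\subset P_0$.
Then
\[
H_B=\res H_P\oplus e(-\omega_J)\res H_P,
\]
and $D_J$ is the projection onto the first summand.
\end{lemma}
\begin{proof}
Let $\CC^\lambda\subset\CC_B$ be the essential image of the fully faithful functor $\BK_\lambda\otimes\Res(\bullet)$ on $\CC_P$.
It depends only on the coordinates $((\lambda,\alpha_j^\vee))_{j\in J}\in\BZ^J$, which we use to name $\lambda$.
The functor $\Phi$ maps $\CC^\lambda$ to $\CC^{\sigma\lambda}$.
Put $\Omega=\{0,-1\}^J$ if the nodes of $J$ are not adjacent, and
\[
\Omega=\{(-1,-1),\ (-1,0),\ (0,-1),\ (0,0),\ (1,0),\ (0,1)\}
\]
in type $A_2$.
In the latter case $P$ has modules $Y_+$ and $Y_-$ with weights $\pm\{(1,0),(-1,1),(0,-1)\}$.
Let $h(\lambda)$ be the sum of the coordinates of $\lambda$.

We first show that $R\Hom_B(\CC^\lambda,\CC^{\lambda'})=0$ for distinct $\lambda,\lambda'\in\Omega$ with $h(\lambda)\geqq h(\lambda')$.
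It suffices to see that $R\Ind_B^P\BK_{\lambda'-\lambda}=0$.
Either $\lambda'-\lambda$ has a coordinate $-1$, or it is $(-2,0)$ or $(0,-2)$.
The first case is Proposition \ref{prop:ind} (iii).
The module $\BK_{(-1,-1)}\otimes Y_+$ is killed by $R\Ind_B^P$ and has weights $(0,-1)$, $(-2,0)$, $(-1,-2)$.
This settles $(-2,0)$, and $(0,-2)$ is symmetric.

Next we show that the $\CC^\lambda$ $(\lambda\in\Omega)$ generate $\CC_B$.
Let $\Sigma$ be the set of $\lambda$ such that $\BK_\lambda$ lies in the subcategory they generate.
If $\lambda\in\Sigma$, $Y\in\rep P$, and all but one of the composition factors of $\BK_\lambda\otimes Y$ have weights in $\Sigma$, then so has the remaining one.
In the non-adjacent case the two-dimensional modules $\Ind_B^P\BK_{\varpi_j}$ give $\Sigma=\BZ^J$ at once.

In type $A_2$, using $Y_-$ at $(0,0)$ we find that $\Sigma$ contains the rectangle $\{-1,0,1\}\times\{-1,0\}$.
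Starting from this rectangle alone, $Y_-$ at $(0,0)$ and $(0,-1)$ gives $(0,1)$ and $(1,-2)$.
Then $Y_+$ at $(1,0)$ and $(1,-1)$ gives $(2,0)$ and $(2,-1)$.
So the rectangle can be moved to the right.
The rule is invariant under translations and under $\lambda\mapsto-\lambda$, whence $\Sigma\supset\BZ\times\{-1,0\}$.
Finally, $Y_+$ gives the other rows one after another.

We may now compute $\Tr(\CC_B,\Phi)$ with objects of the $\CC^\lambda$ $(\lambda\in\Omega)$.
As $h$ is $\sigma$-invariant, a term \eqref{eq:HH} is acyclic unless all the $Y_i$ lie in a single $\CC^\lambda$ with $\sigma\lambda=\lambda$.
The fixed points of $\sigma$ in $\Omega$ are $0$ and $-\omega_J$.
Together with Lemma \ref{lem:trace} this gives the decomposition.
The last assertion holds because $\mathsf D_J$ kills $\CC^{-\omega_J}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}}
We claim that the map
\begin{equation}\label{eq:claim}
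H_{P_0}\otimes_{Z_{P_0}}Z_B\to H_B
\end{equation}
is bijective.
For an orbit $J$ the elements $1$, $e(-\omega_J)$ form a basis of $Z_B$ over $Z_{P_J}$.
So for $P_0=P_J$ the claim is Lemma \ref{lem:rank1}.

Let $P_0=G$.
The Demazure operator
\[
\partial_J(f)=\frac{f-e(-\beta_J)s_J(f)}{1-e(-\beta_J)}
\]
on $Z_B$ is $Z_{P_J}$-linear, fixes $1$ and kills $e(-\omega_J)$.
By Lemma \ref{lem:rank1}, $D_J$ acts on $H_B=H_{P_J}\otimes_{Z_{P_J}}Z_B$ as $1\otimes\partial_J$.
Hence
\begin{equation}\label{eq:hecke}
D_J^2=D_J,\qquad D_Jf=s_J(f)D_J+\frac{f-s_J(f)}{1-e(-\beta_J)}\qquad(f\in Z_B).
\end{equation}
If $J'$ is $\sigma$-stable and $w_{J'}=s_{J_1}\cdots s_{J_m}$ is reduced in $W^\sigma$, then $\mathsf D_{J'}\cong\mathsf D_{J_1}\cdots\mathsf D_{J_m}$ by Proposition \ref{prop:ind} (ii).
This isomorphism is made from units and counits, so it is compatible with $\Phi$.
Therefore the $D_J$ satisfy the braid relations of $W^\sigma$, and their product along a reduced expression of $w_I$ is $D_I$.

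Let $\CH$ be the algebra generated by $Z_B$ and symbols $D_J$, subject to \eqref{eq:hecke} and the braid relations.
It acts on $H_B$, and on $Z_B$ through the $\partial_J$.
It is spanned over $Z_B$ by the reduced products $D_w$ $(w\in W^\sigma)$.
The corresponding operators $\partial_w$ are triangular with respect to the elements of $W^\sigma$, hence linearly independent over $Z_B$.
So $\CH$ acts faithfully on $Z_B$.

By the Pittie-Steinberg theorem for $\Delta_\sigma$, the ring $Z_B$ is free of finite rank over $Z$, and the pairing $(f,g)\mapsto\partial_{w_I}(fg)$ is perfect (\cite{St2}, \cite[1.6]{KL}, \cite{HLS}; this holds over $\BZ$).
Let $\{a_i\}$, $\{a'_i\}$ be dual bases.
The identities
\[
\sum_ia_iD_Ia'_i=1,\qquad D_IfD_I=\partial_{w_I}(f)D_I\quad(f\in Z_B)
\]
hold on $Z_B$, hence in $\CH$, hence on $H_B$.
As $D_IH_B=\res H_G$, the map $m\mapsto\sum_iD_I(a'_im)\otimes a_i$ is inverse to \eqref{eq:claim}.
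This proves the claim.

Let $C$ be the cone of $M_{P_0}(X)\otimes_{Z_{P_0}}Z_B\to R\Ind_B^{P_0}M_B(X)$.
The claim says that $R\Hom_{P_0}(V,C)=0$ for all $V\in\rep P_0$.
If $C$ were nonzero, its lowest cohomology would contain a nonzero finite-dimensional submodule $V$, which is a contradiction.
\qed

\section{Regular parameters}
\subsection{}
In this section we prove the following.

\begin{theorem}\label{thm:gen}
Let $F$ be regular.
For every $X\in\rep B$ the object $M_F(X)$ lies in the thick subcategory of $D^b(\CY_F(B))$ generated by the $M_F(V)$ with $V\in\rep G$.
\end{theorem}

Write $M_F(\nu)=M_F(\BK_\nu)$.
For $X,Y\in\rep P$, formula \eqref{eq:coend} gives a morphism in $\CY(P)$,
\begin{equation}\label{eq:rot}
M_P(X\otimes Y)\to M_P(Y^\sigma\otimes X),\qquad
x\otimes y\mapsto\sum_i(k_{2\rho}v_i\otimes x)\otimes c_{v_i^*,y}.
\end{equation}
It is natural in $X$ and $Y$, and compatible with restriction to $B$.
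For $P=B$, $X=\BK_\xi$ and $Y=\BK_\lambda$ it sends the generator $1$ to $1\,e(\lambda)$, so it is an isomorphism.
Therefore \emph{the isomorphism class of $M_F(\nu)$ depends only on $\bar\nu$}.

The lengths $|\bar\nu|$ $(\nu\in\Lambda)$ form a discrete set, on which we can argue by induction.
For such a length $a$, let $\CT_a(F)$ and $\CT_{<a}(F)$ be the thick subcategories of $D^b(\CY_F(B))$ generated by the $M_F(\nu)$ with $|\bar\nu|\leqq a$ and $|\bar\nu|<a$ respectively.
Let $\CQ_a(F)=\CT_a(F)/\CT_{<a}(F)$ be the Verdier quotient.
These categories are $F$-linear.

\subsection{Intertwining functors}
Let $J$ be a $\sigma$-orbit, and put $P=P_J$, $s=s_J$, $\omega=\omega_J$.
For $N\in\rep P$, an endomorphism of $M_P(N)$ induces endomorphisms of $M_B(N)=M_P(N)\otimes_{\CO(P)}\CO(B)$ and of $M_F(N)$.

\begin{lemma}\label{lem:split}
Let $\nu\in\Lambda$ satisfy $|\bar\nu|=a$ and $(\bar\nu,\alpha_j^\vee)>0$ for $j\in J$.
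There are $N\in\rep P$, all of whose weights $\eta$ satisfy $|\bar\eta|\leqq a$, and $\psi\in\End(M_P(N))$ with the following property.
For every regular $F$ there is an isomorphism
\[
M_F(N)\cong M_F(\nu)\oplus M_F(s\nu)\quad\text{in }\CQ_a(F),
\]
under which $\psi$ acts by $e(\omega)$ on the first summand and by $e(s\omega)$ on the second.
\end{lemma}
\begin{proof}
Fix $j\in J$.
Without changing $\bar\nu$ we may assume that $(\nu,\alpha_i^\vee)=0$ for $i\in J\setminus\{j\}$.
Put
\[
X=\Ind_B^P\BK_{\nu-\varpi_j},\qquad Y=\Ind_B^P\BK_{\varpi_j},\qquad N=X\otimes Y.
\]
As a $B$-module, $N$ has the quotient $\BK_\nu$ and the submodule $\BK_{s\nu}$.
The vectors $\bar\alpha_i$ $(i\in J)$ coincide.
So for the weight $\eta$ of any other composition factor, $\bar\eta$ lies in the open segment from $s\bar\nu$ to $\bar\nu$, and $|\bar\eta|<a$.
We get a distinguished triangle in $\CQ_a(F)$,
\begin{equation}\label{eq:tri}
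M_F(s\nu)\to M_F(N)\to M_F(\nu)\xrightarrow{\ \delta\ }M_F(s\nu)[1].
\end{equation}

Composing \eqref{eq:rot} with $M_P(c_{Y^\sigma,X})$ gives $M_P(X\otimes Y)\to M_P(X\otimes Y^\sigma)$.
We repeat this $r=|J|$ times.
Since $\sigma^r$ fixes $J$ pointwise, we have $Y^{\sigma^r}=Y$, and we obtain an endomorphism $\psi_0$ of $M_P(N)$.

Each step is compatible with the highest weight quotients and with the lowest weight submodules of the two factors.
Let $(\xi,\lambda)$ be the pair of highest weights, or the pair of lowest weights, of $(X,Y)$.
Then $\omega'=\sum_{i=1}^r\sigma^i\lambda$ is $\omega$ or $s\omega$ respectively.
On these lines only the Cartan part of $R$ acts.
So $\psi_0$ induces on $M_B(\BK_{\xi+\lambda})$ the map
\[
1\mapsto q^{(\omega',\xi)}1\,e(\omega')=q^{-(\omega',\lambda)}z_{e(\omega')}(1).
\]
In both cases $(\omega',\lambda)=(\omega,\varpi_j)$.
Put $\psi=q^{(\omega,\varpi_j)}\psi_0$.
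Then $(e(s\omega),\psi,e(\omega))$ is an endomorphism of the triangle \eqref{eq:tri}.
The element $e(\omega)-e(s\omega)=e(\omega)(1-e(-\beta_J))$ is invertible in $F$.
Hence $\delta=0$, and the triangular endomorphism $\psi$ can be diagonalized.
\end{proof}

Let $F^s$ be the algebra $F$ with its $Z_B$-structure twisted by $s$.
It is regular if $F$ is.

\begin{lemma}\label{lem:inter}
For regular $F$ there is an equivalence $\CQ_a(F)\cong\CQ_a(F^s)$ which sends $M_F(\nu)$ to $M_{F^s}(s\nu)$ whenever $|\bar\nu|=a$.
\end{lemma}
\begin{proof}
If $s\bar\nu=\bar\nu$, we may assume without changing $\bar\nu$ that $\BK_\nu$ is a $P$-module.
Otherwise Lemma \ref{lem:split} applies to $\nu$ or to $s\nu$.
By induction on $a$, it follows that $\CT_a(F)$ is generated by the $M_F(N)$, where $N\in\rep P$ and all weights $\eta$ of $N$ satisfy $|\bar\eta|\leqq a$.
The same holds for $\CT_{<a}(F)$ with strict inequalities.

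The functors $M_F$ and $M_{P,F}$ are exact, so their right adjoints preserve injectives.
Hence the derived functor of $\Ind_B^P:\CY_F(B)\to\CY_F(P)$ is computed on the underlying modules.
For $N\in\rep P$ and $C\in D^b(\CY_F(B))$ we obtain
\[
R\Hom(M_F(N),C)=R\Hom_B(N,C)=R\Hom(M_{P,F}(N),R\Ind_B^PC).
\]
By Corollary \ref{cor:ind}, $R\Ind_B^P$ is therefore fully faithful on $\CT_a(F)$.
Bounded derived categories are idempotent complete.
So its essential image is the thick subcategory of $D^b(\CY_F(P))$ generated by the $M_{P,F}(N)$, with $N$ as above.

Since $s$ fixes $Z_P$, we have $\CY_F(P)=\CY_{F^s}(P)$ and $M_{P,F}=M_{P,F^s}$.
We thus obtain an $F$-linear equivalence $\CQ_a(F)\cong\CQ_a(F^s)$.
It sends $M_F(N)$ to $M_{F^s}(N)$ and respects the endomorphisms coming from $M_P(N)$.
This proves the assertion when $s\bar\nu=\bar\nu$.
In the situation of Lemma \ref{lem:split}, the equivalence matches the eigensummands of $\psi$ which have the same eigenvalue in $F$.
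Passing from $F$ to $F^s$ exchanges the images of $e(\omega)$ and $e(s\omega)$, and hence exchanges $\nu$ and $s\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}
We first show that
\begin{equation}\label{eq:orth}
\Hom_{\CQ_a(F)}(M_F(\xi),M_F(\nu)[i])=0\qquad(|\bar\xi|=|\bar\nu|=a,\ \bar\xi\ne\bar\nu,\ i\in\BZ).
\end{equation}
By Lemma \ref{lem:inter} we may assume that $\bar\nu$ is dominant.
For $Y\in\rep B$, $y\in Y_\eta$ and $y^*\in(Y_{\eta'})^*$, the coefficient $c_{y^*,y}$ vanishes unless $\eta-\eta'\in Q^+$.
By \eqref{eq:coend}, the weights of $M_F(\nu)$ therefore lie in $\nu+Q^++(1-\sigma)\Lambda$.
The injective hull of $\BK_\eta$ has weights in $\eta+Q^+$.
Hence
\[
R\Hom(M_F(\xi),M_F(\nu))=R\Hom_B(\BK_\xi,M_F(\nu))
\]
vanishes unless $\bar\xi=\bar\nu+\bar\gamma$ with $\gamma\in Q^+$.
In that case either $\gamma=0$ or $|\bar\xi|>a$.
In particular $M_F(\nu)$ is right orthogonal to $\CT_{<a}(F)$, so morphisms into its shifts do not change on passing to $\CQ_a(F)$.
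This proves \eqref{eq:orth}.

Now let $\nu\in\Lambda$ be arbitrary and put $a=|\bar\nu|$.
Choose $\lambda\in\Lambda^+$ with $\bar\lambda\in W^\sigma\bar\nu$, and put $V=\Ind_B^G\BK_\lambda$.
For a weight $\xi$ of $V$ take $w\in W^\sigma$ such that $w\bar\xi$ is dominant.
Then $\gamma=\lambda-w\xi$ lies in $Q^+$, and $a^2\geqq|\bar\xi|^2+|\bar\gamma|^2$.
So $|\bar\xi|\leqq a$, with equality only for $\xi\in W^\sigma\lambda$.
The same inequality shows that the weights in $W^\sigma\lambda$ have distinct averages, and they have multiplicity one.
By \eqref{eq:orth},
\[
M_F(V)\cong\bigoplus_{\xi\in W^\sigma\lambda}M_F(\xi)\quad\text{in }\CQ_a(F).
\]
Thus $M_F(\nu)$ lies in the thick subcategory generated by $M_F(V)$ and $\CT_{<a}(F)$.
The theorem follows by induction on $a$.
\qed

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Global sections}
The forgetful functor $\Mod(\Di_F)\to\Rep B$ has the exact left adjoint $X\mapsto\Di_F(X)$.
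So it preserves injectives, and $R^i\Gamma(M)=\Ext^i_B(\BK,M)$.
Each $R^i\Ind_B^GM$ is an $\CO(G)$-module in $\Rep G$, hence an injective $G$-module by the fundamental theorem of Hopf modules.
Therefore
\[
R^i\Gamma(M)=(R^i\Ind_B^GM)^G.
\]
In particular $\Gamma$ has finite cohomological dimension, say $n$, and the $R^i\Gamma$ commute with direct sums.
Thus $\Di_F$ is a compact object of $D(\Mod(\Di_F))$.

By Proposition \ref{prop:flat} the bar complex, with terms $\Ei\otimes\CA^{\otimes m}\otimes M_F(\BK)$, is a left resolution of $\Di_F$ in $\Rep B$.
By Corollary \ref{cor:ind}, \eqref{eq:A} and Proposition \ref{prop:ind} (i), its terms are acyclic for $\Ind_B^G$, and $\Ind_B^G$ turns it into the bar complex of the $\CA$-module $\CA\otimes_ZF$.
As $\Ind_B^G$ has finite cohomological dimension, $\Di_F$ is acyclic and
\[
\Ind_B^G\Di_F=\Ei\otimes_\CA(\CA\otimes_ZF)=\CO(G)\otimes\Ui_F.
\]
Taking $G$-invariants gives $R\Gamma(\Di_F)=\Ui_F$, where $1$ corresponds to the generator of $\Di_F$.
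So $\Di_F$ is compact, has no higher self-extensions, and has endomorphism ring $(\Ui_F)^{\rm op}$.
By derived Morita theory \cite{Ke}, the left adjoint ${\mathcal L}=\Di_F\otimes^L_{\Ui_F}(\bullet)$ of $R\Gamma$ is fully faithful, and it is an equivalence if $\Di_F$ generates.
This proves (i).

\subsection{The derived equivalence}
Let $F$ be regular.
For $V\in\rep G$ and $M\in\Mod(\Di_F)$, the matrix $T_{V^*}$ is a natural $B$-isomorphism from $V^*\otimes M$ to a sum of $\dim V$ copies of $M$.
Hence $\Hom_B(V,M)\cong\Gamma(M)^{\oplus\dim V}$, that is, $\Di_F(V)\cong(\Di_F)^{\oplus\dim V}$.
Applying the exact functor \eqref{eq:free} to Theorem \ref{thm:gen}, we find that every $\Di_F(X)$ with $X\in\rep B$ lies in the thick subcategory generated by $\Di_F$.

A cocycle in a complex of $\Di_F$-modules lies in a finite-dimensional $B$-submodule $X$ consisting of cocycles.
So a complex with nonzero cohomology receives a nonzero morphism from a shift of some $\Di_F(X)$.
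Thus $\Di_F$ generates, and $R\Gamma$ is an equivalence.

The inverse ${\mathcal L}$ preserves $D^{\leqq0}$.
For $C\in D^{\geqq0}$ and $M\in D^{\leqq-n-1}$ we have $\Hom(M,{\mathcal L}C)=\Hom(R\Gamma(M),C)=0$, so that ${\mathcal L}C\in D^{\geqq-n}$.
Hence both functors preserve boundedness, and (ii) is proved.

Assume in addition that $\Ei\otimes F$ is left noetherian.
It is free over $\Ui\otimes F$, so $\Ui_F$ is left noetherian.
The two categories in (iii) are then the subcategories of the bounded derived categories with coherent, resp.\ finitely generated, cohomology.
A coherent module has a left resolution by objects $\Di_F(X)$ with $X\in\rep B$, and each $R\Gamma(\Di_F(X))$ is a perfect complex.
As $n$ is finite, the cohomology of a coherent module is finitely generated.
Conversely, a resolution by free modules of finite rank shows that ${\mathcal L}$ takes a finitely generated module to a complex with coherent cohomology.

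Let $\BK=\BC$ and $q=\zeta$ be as in \cite{T2}.
The subalgebras $Z_{Fr}(U_\zeta)$ and $\BC[G]$ are central in $E$, and $E$ is a finite module over their tensor product \cite{DP,DL}.
So $E\otimes F$ is noetherian if $F$ is.
Since $E$ is faithfully flat as a right $\Ei$-module, $\Ei\otimes F$ is left noetherian.
This proves (iii).

\subsection{Dominant parameters}
By (ii), it suffices for (iv) to show that $\Gamma$ is exact for dominant $t$.
Let $m$ be a $B$-eigenvector of weight $\nu$ in an object of $\CY_t(B)$.
Only the Cartan part of $R$ acts on $m\otimes V$.
So by \eqref{eq:z} an element $f=\sum a_\lambda e(\lambda)$ of $Z\subset\CA$ acts by
\[
K(f)m=\sum a_\lambda q^{-(\nu,\lambda)}m\,e(\lambda)=f(tq^{-2\nu})m.
\]
Let $M\in\Mod(\Di_t)$.
A finite-dimensional $B$-submodule of $M$ generates an $\CA$-submodule with a finite filtration whose quotients are generated by eigenvectors.
As $\mu(Z)$ commutes with $\mu(\CA)$, it acts by a character on each quotient.
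Hence the $B$-module $M$ is the direct sum of the generalized eigenspaces of $\mu(Z)$.

Let $M'$ be the generalized eigenspace for $W^\sigma t$.
Then $\Gamma(M)$ is contained in the weight space $M'_0$.
If $m\in M'_0$ were not invariant, the $B$-module it generates would contain an eigenvector of weight $-\gamma$ with $0\ne\gamma\in Q^+$.
This would give $tq^{2\gamma}\in W^\sigma t$, contrary to dominance.
So $\Gamma(M)=M'_0$, which is exact in $M$.
The proof of Theorem \ref{thm:main} is finished.
\qed

\subsection{Tanisaki's conjectures}
\begin{corollary}\label{cor:T}
Conjectures 2.6, 2.14 and 5.2 of \cite{T2} are true.
Consequently, both functors in \cite[Theorem 2.8]{T2} are equivalences for every regular $t$ and every $\ell$ considered there.
\end{corollary}
\begin{proof}
Take $\sigma=1$.
The action on $M_P(\BK)=\CO(P)$ is $f\mapsto\sum u_{(1)}\cdot f\cdot Su_{(0)}$.
The antipode of $\CO(P)$ turns it into $f\mapsto\sum u_{(0)}\cdot f\cdot S^{-1}u_{(1)}$, which is the action on $\CO(P)_{\rm ad}$ in \cite{T3}.
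This identification commutes with restriction from $G$ to $B$.
The factor $q^{(2\rho,\lambda)}$ in $e(\lambda)$ accounts for the shifted action of $W$ used there.
Hence Theorem \ref{thm:ind} for $P_0=G$ and $X=\BK$ is \eqref{eq:conj}, in the form \cite[(1.2)]{T3}.
By \cite[Remark 5.3]{T2} this is Conjecture 5.2, and it is shown in \cite{T2} that Conjecture 5.2 implies the other two.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APW} Andersen, H. H., Polo, P., Wen, K.: Representations of quantum algebras. Invent. Math. {\bf 104} (1991), 1--59.
\bibitem{AK} Arkhipov, S., Kanstrup, T.: Demazure descent and representations of reductive groups. arXiv:1303.3780.
\bibitem{BK1} Backelin, E., Kremnizer, K.: Quantum flag varieties, equivariant quantum $\mathcal D$-modules, and localization of quantum groups. Adv. Math. {\bf 203} (2006), 408--429.
\bibitem{BK2} Backelin, E., Kremnizer, K.: Localization for quantum groups at a root of unity. J. Amer. Math. Soc. {\bf 21} (2008), 1001--1018.
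\bibitem{BaK} Balagovi\'c, M., Kolb, S.: Universal K-matrix for quantum symmetric pairs. J. Reine Angew. Math. {\bf 747} (2019), 299--353.
\bibitem{BW} Bao, H., Wang, W.: Canonical bases arising from quantum symmetric pairs. Invent. Math. {\bf 213} (2018), 1099--1177.
\bibitem{BBJ} Ben-Zvi, D., Brochier, A., Jordan, D.: Quantum character varieties and braided module categories. Selecta Math. {\bf 24} (2018), 4711--4748.
\bibitem{BN} Ben-Zvi, D., Nadler, D.: Nonlinear traces. arXiv:1305.7175.
\bibitem{Be} Bezrukavnikov, R.: Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves. Invent. Math. {\bf 166} (2006), 327--357.
\bibitem{BMR} Bezrukavnikov, R., Mirkovi\'c, I., Rumynin, D.: Localization of modules for a semisimple Lie algebra in prime characteristic. Ann. of Math. {\bf 167} (2008), 945--991.
\bibitem{BMR2} Bezrukavnikov, R., Mirkovi\'c, I., Rumynin, D.: Singular localization and intertwining functors for reductive Lie algebras in prime characteristic. Nagoya Math. J. {\bf 184} (2006), 1--55.
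\bibitem{DM} De Commer, K., Matassa, M.: Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices. arXiv:1809.08471.
\bibitem{DL} De Concini, C., Lyubashenko, V.: Quantum function algebra at roots of 1. Adv. Math. {\bf 108} (1994), 205--262.
\bibitem{DP} De Concini, C., Procesi, C.: Quantum groups. In: Lecture Notes in Math. {\bf 1565}, Springer, 1993, 31--140.
\bibitem{HLS} Harada, M., Landweber, G., Sjamaar, R.: Divided differences and the Weyl character formula in equivariant K-theory. Math. Res. Lett. {\bf 17} (2010), 507--527.
\bibitem{HSS} Hoyois, M., Scherotzke, S., Sibilla, N.: Higher traces, noncommutative motives, and the categorified Chern character. Adv. Math. {\bf 309} (2017), 97--154.
\bibitem{Ka} Kashiwara, M.: The crystal base and Littelmann's refined Demazure character formula. Duke Math. J. {\bf 71} (1993), 839--858.
\bibitem{KL} Kazhdan, D., Lusztig, G.: Proof of the Deligne-Langlands conjecture for Hecke algebras. Invent. Math. {\bf 87} (1987), 153--215.
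\bibitem{Ke} Keller, B.: Deriving DG categories. Ann. Sci. \'Ecole Norm. Sup. {\bf 27} (1994), 63--102.
\bibitem{Ko1} Kolb, S.: Quantum symmetric Kac-Moody pairs. Adv. Math. {\bf 267} (2014), 395--469.
\bibitem{Ko2} Kolb, S.: Braided module categories via quantum symmetric pairs. Proc. London Math. Soc. {\bf 121} (2020), 1--31; arXiv:1705.04238.
\bibitem{Le} Letzter, G.: Symmetric pairs for quantized enveloping algebras. J. Algebra {\bf 220} (1999), 729--767.
\bibitem{Ma} Masuoka, A.: On Hopf algebras with cocommutative coradicals. J. Algebra {\bf 144} (1991), 451--466.
\bibitem{RH} Ryom-Hansen, S.: A $q$-analogue of Kempf's vanishing theorem. Mosc. Math. J. {\bf 3} (2003), 173--187.
\bibitem{SK} Samokhin, A., van der Kallen, W.: Highest weight category structures on $rep(B)$ and full exceptional collections on generalized flag varieties over $\mathbb Z$. arXiv:2407.13653.
\bibitem{SZ} Song, J., Zhang, W.: Representations of quantum symmetric pairs at roots of unity. arXiv:2601.19670.
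\bibitem{St1} Steinberg, R.: Endomorphisms of linear algebraic groups. Mem. Amer. Math. Soc. {\bf 80} (1968).
\bibitem{St2} Steinberg, R.: On a theorem of Pittie. Topology {\bf 14} (1975), 173--177.
\bibitem{T0} Tanisaki, T.: The Beilinson-Bernstein correspondence for quantized enveloping algebras. Math. Z. {\bf 250} (2005), 299--361.
\bibitem{T2} Tanisaki, T.: Differential operators on quantized flag manifolds at roots of unity II. Nagoya Math. J. {\bf 214} (2014), 1--52. Numbering as in arXiv:1101.5848.
\bibitem{T3} Tanisaki, T.: Differential operators on quantized flag manifolds at roots of unity III. arXiv:2006.11491.
\bibitem{T4} Tanisaki, T.: Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity. arXiv:2109.03319.
\bibitem{T5} Tanisaki, T.: The Koszul complex and a certain induced module for a quantum group. arXiv:2212.12625.
\bibitem{XZ} Xiao, L., Zhu, X.: On vector-valued twisted conjugate invariant functions on a group. arXiv:1802.05299.
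\end{thebibliography}

\end{document}
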